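# The stable averaging formula and the Harris–Viehmann conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures on the cohomology of local shtuka spaces, for all reductive groups over $p$-adic fields, all cocharacters, and with the Weil group action. The first is Shin's averaging formula for stable characters, with Fargues–Scholze parameters. The second is the Harris–Viehmann conjecture, with no Hodge–Newton hypothesis. Together they give a closed formula for the cohomology on stable characters.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with absolute Galois group $\Gamma$, and let $G$ be a connected reductive group over $F$. Fix $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. For $b\in B(G)$, let $i_b$ be the inclusion of the stratum $\mathrm{Bun}_G^b$. Sheaves on it are complexes of smooth $G_b(F)$-representations.

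An algebraic representation $V$ of $\hat G\rtimes W_E$, with $E/F$ finite, defines a Hecke operator $T_V$ [FS]. For $\rho$ of finite length put
$$\mathrm{Mant}_{b,V}(\rho)=[i_1^*T_Vi_{b*}\rho],\qquad \mathrm{Mant}^c_{b,V}(\rho)=[i_1^*T_Vi_{b!}\rho]$$
in the Grothendieck group of $G(F)\times W_E$-representations.

Suppose $V$ is attached to a cocharacter $\mu$; it is $r_\mu$ or its dual, according to sign conventions. By [HKW, Prop. 6.4.5], $\mathrm{Mant}_{b,V}(\rho)$ is then the class of
$$\varinjlim_K R\mathrm{Hom}_{G_b(F)}\big(R\Gamma_c(\mathrm{Sht}_{G,b,\mu,K},\mathcal S_\mu),\rho\big).\tag{1}$$
For minuscule $\mu$ this is Mantovan's functor, up to a sign and a Tate twist.

### Previous results

*The averaging formula.* Shin [Shi] proved it by global methods for unramified groups of EL type and a dense set of representations. Bertoloni Meli [BM2] formulated stable and endoscopic versions. He proved them in PEL type under a list of global hypotheses, and noted that no local proof was known. His hypotheses were verified in [BMN] for supercuspidal parameters of odd unramified unitary similitude groups. Hamann [Ham] gave a local proof for sufficiently generic toral parameters.

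For general $G$ and $\rho$, Hansen–Kaletha–Weinstein [HKW] computed the character of (1) on elliptic elements. Gulotta [Gu] extended this to part of the non-elliptic set. Both results ignore the Weil action.

*The Harris–Viehmann conjecture.* This is [RV, Conj. 8.4], as corrected in [BM1, Conj. 3.2.1]. It is known in Hodge–Newton reducible cases, by work of Boyer, Mantovan, Shen, Hong, Hansen, Gaisin–Imai, Hamann–Imai [HI, Thm. 1.11] and Nair–Zhou [NZ]. The history is surveyed in [NZ].

### New results

Write $i_P^G$ and $r_P$ for normalized induction and Jacquet functors, and $\varphi_\pi$ for the Fargues–Scholze parameter of $\pi$. Let $G^*$ be the quasi-split inner form of $G$.

A virtual representation $\Theta$ of $G^*(F)$ is *stable* if its character is constant on strongly regular stable classes. Its *transfer* $\Theta^H$ to an inner twist $H$ has the same character at matching elements, with no sign.

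For $b\in B(G)$, let $P_b=M_bU_b\subset G^*$ be the Harder–Narasimhan parabolic, with $U_b$ corresponding to the positive slopes of the adjoint bundle. Then $G_b$ is an inner twist of $M_b$. Put $e(b)=(-1)^{\langle2\rho_G,\kappa(b)\rangle}$ and
$$\mathrm{Red}_b\Theta=(r_{\bar P_b}\Theta)^{G_b}\,\delta_{P_b}^{1/2},\qquad \mathrm{Red}^c_b\Theta=(r_{P_b}\Theta)^{G_b}\,\delta_{P_b}^{1/2}.$$

**Theorem A (stable averaging formula).** *Let $\Theta$ be stable. Suppose $V\circ\varphi_\pi|_{W_E}$ has the same semisimplification $\xi$ for all irreducible $\pi$ occurring in $\Theta$. Then*
$$\sum_{b\in B(G)}e(b)\,\mathrm{Mant}_{b,V}(\mathrm{Red}_b\Theta)=\Theta^G\boxtimes\xi .$$
*Moreover, the class $A_\Theta=\sum_b e(b)[i_{b!}\mathrm{Red}^c_b\Theta]$ satisfies $T_VA_\Theta=A_\Theta\boxtimes\xi$ on every stratum.*

By Hansen [Han], the part $\Theta_\varphi$ of a stable $\Theta$ with a given parameter $\varphi$ is again stable. So Theorem A covers all stable characters.

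**Theorem B (Harris–Viehmann conjecture).** *Let $P=MU$ be a parabolic subgroup of $G$, and let $\beta\in B(M)$ have image $b\in B(G)$. Suppose the vector bundle $\mathcal E_\beta\times^M\mathrm{Lie}\,U$ has only positive slopes, so that $G_b=M_\beta$. Let $h$ be its degree. Then for all $V$ and all $\rho$ of finite length,*
$$\mathrm{Mant}^G_{b,V}(\rho\,\delta_P^{1/2})=(-1)^h\,i_P^G\,\mathrm{Mant}^M_{\beta,V|\hat M}(\rho).$$
*The same holds for $\mathrm{Mant}^c$.*

For minuscule $\mu$, decomposing $V|\hat M$ gives the sum over cocharacters of $M$ that appears in [RV].

Let $n(M)$ be the split rank of the centre of $M$. Let $V_d$ be the weight spaces of $V$ under $\hat A_M=Z(\hat M)^{\Gamma,\circ}$. Each weight $d$ has a slope $\mathrm{sl}(d)=\pm d$, defined in (S3) below. Let $V^P$ be the sum of the $V_d$ for which $\mathrm{sl}(d)$ is strictly positive on all fundamental weights belonging to $P$.

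**Corollary C.** *Let $G$ be quasi-split and $\Theta$ stable. Then*
$$\sum_{b\ \mathrm{basic}}e(b)\,\mathrm{Mant}_{b,V}(\Theta^{G_b})=\sum_{P=MU}(-1)^{n(M)-n(G)}\sum_{\varphi}i_P^G\big((r_{\bar P}\Theta)_\varphi\big)\boxtimes(V^P\circ\varphi).$$
*Here $P$ runs over standard parabolics and $\varphi$ over parameters for $M$.*

If $V|\hat G$ is irreducible, only one $b$ contributes. For Weil restrictions of $\mathrm{GL}_n$, Corollary C and Theorem B compute the class of (1) for all $b$, $\mu$ and $\rho$.

If $\Theta$ is a combination of supercuspidals, Theorem A is the Kottwitz conjecture summed over the packet, for Fargues–Scholze parameters. It includes the Weil action and has no error term.

We do not prove the endoscopic variants of the averaging formula, and we do not compare $\varphi_\pi$ with other constructions of parameters.

### Method

Theorem A starts from the key idea of [Gu]: a strongly regular automorphism reduces a $G$-bundle to its centralizer $T$, whether or not $T$ is elliptic. The character of a sheaf is therefore a function of $t\in T(F)$ and $\lambda\in B(T)$, and Hecke operators act by convolution in $\lambda$. A stable character should give the function that is constant in $\lambda$.

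The obstacle, isolated in [Gu], is that for non-elliptic $T$ this function contains unknown boundary terms. We replace it by its expansions in the different chambers, which we define by geometric constant terms. We then compute the jump across each wall.

Theorem B uses the same families of unramified twists, together with a local finiteness property of Frobenius.

The use of Hecke operators to detect stability on the elliptic set is due to Fu [Fu]; see also [KV, Han].

## 2. Tools

### Representations

For $H$ reductive over $F$, let $R(H)$ be the complexified Grothendieck group of finite length representations. Let $\mathrm{Fil}^nR(H)$ be spanned by inductions from Levi subgroups $L$ with $n(L)\ge n$. Put $\bar R(H)=R(H)/\mathrm{Fil}^{n(H)+1}$, and let $\bar r_Q$ be $r_Q$ followed by projection to $\bar R$.

**(R1)** An element of $\bar R(H)$ is determined by its character on the strongly regular elliptic set (Kazhdan; see [HKW, App. C]). The irreducibles with nonzero image in $\bar R(H)$ are called *elliptic*. They form countably many orbits under unramified twisting [BDK].

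**(R2)** Let $x\in\mathrm{Fil}^n$ and let $Q$ have Levi $L$. By the geometric lemma, $\bar r_Qx=0$ if $n(L)<n$. If $n(L)=n$, then $\bar r_Qx$ does not depend on $Q$.

Conversely, suppose that for each $L$ with $n(L)<n$ we have $\bar r_Qx=0$ for some $Q$ with Levi $L$. Then $x\in\mathrm{Fil}^n$. Indeed, let $x\in\mathrm{Fil}^m$ with $m<n$. Write $x\equiv\sum_L i_L^Hy_L$ modulo $\mathrm{Fil}^{m+1}$, with $L$ running over conjugacy classes with $n(L)=m$, and $y_L$ invariant under the normalizer of $L$. Then $\bar r_Qx$ is a positive multiple of $\bar y_L$, so $x\in\mathrm{Fil}^{m+1}$.

By the trace Paley–Wiener theorem [BDK], it follows that $\mathrm{Fil}^n$ is cut out by equations $\mathrm{tr}(f|x)=0$ with $f\in C_c^\infty(H(F))$.

**(R3)** Transfers of stable virtual representations of a quasi-split group exist ([Ar96, §6], [MW, Ch. XI]). Jacquet functors preserve stability and commute with transfer. This follows from Casselman's formula [Cas]: the character of the unnormalized Jacquet module at $ta$ equals $\Theta(ta)$ for $a$ central in the Levi and sufficiently contracting, and these values determine it.

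**(R4)** The Euler–Poincaré pairing, computed with fixed central character, induces a positive definite Hermitian form on $\bar R(H)$. This is Kazhdan's orthogonality conjecture ([SS, III.4], [Bez]). For a noncompact centre it can also be read off from [OS, Thm. 5.2] and [Ar93, §6].

### Sheaves

We use the six-functor formalism of [HHS], the $\ell$-adic realization of [Sch]. On $\mathrm{Bun}_G$ it gives the category $D_{\rm lis}$ of [FS]. Only semisimplifications of Weil actions will matter.

**(S1)** [FS, IX.2] We have $T_VA=h_{2!}(h_1^*A\otimes\mathcal S_V)$. These functors preserve compact objects and ULA objects, and are monoidal in $V$. The functor $T_{V^\vee}$ is a two-sided adjoint of $T_V$, with $w\in W_E$ adjoint to $w^{-1}$. Verdier duality satisfies $\mathbb DT_V=T_{V'}\mathbb D$, where $V'$ is the dual of the Chevalley twist of $V$.

Parameters are preserved by Hecke operators. They are compatible with parabolic induction, contragredients, and maps inducing an isomorphism of adjoint groups [FS, Thm. I.9.6, IX.5].

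**(S2)** Consider $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$. Let $h$ be the locally constant degree of the bundle $\mathrm{Lie}\,U$. The map $\mathfrak q$ is smooth, and its dualizing complex, like that of $\mathrm{Bun}_P$, is $\delta_P[-2h]$ [HI, Prop. 1.1, Thm. 1.6]. Put $I_P=\delta_P^{1/2}[-h]$ and
$$\mathrm{Eis}_P=\mathfrak p_!(\mathfrak q^*(-)\otimes I_P),\qquad \mathrm{CT}_P=\mathfrak q_!(\mathfrak p^*(-)\otimes I_P).$$
Constant terms are transitive, by base change. By [HHS, Thms. 1.2.1, 1.3.1], the following hold for any coefficient ring.

- $\mathrm{Eis}_P$ is left adjoint to $\mathrm{CT}_{\bar P}$, and $\mathbb D\,\mathrm{CT}_P=\mathrm{CT}_{\bar P}\,\mathbb D$.
- $\mathrm{Eis}_P$ preserves compact objects, and ULA objects supported on finitely many components.
- $\mathrm{CT}_P$ and $i_{b*}$ preserve ULA objects, and send compact objects to objects with compact stalks.

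**(S3)** Put $\Lambda_M=X^*(\hat A_M)=\pi_1(M)_\Gamma/\text{torsion}$. Define $\deg=\pm\kappa:B(M)\to\Lambda_M$, with the universal sign for which $T_V$ lowers degrees by $d$ when $V=V_d$. Let $\mathrm{sl}(d)$ be the Harder–Narasimhan slope of a semistable $M$-bundle of degree $d$.

Each $\chi\in\hat A_M$ gives an unramified character of every $M_\beta(F)$. These glue to a local system $\mathcal L_\chi$ on $\mathrm{Bun}_M$, pulled back from the maximal split quotient torus. Let $|\cdot|:W_F\to\mathbb Z$ be the degree, suitably signed. The projection formula and the case of $\mathbb G_m$ give
$$T_{V_d}(A\otimes\mathcal L_\chi)=T_{V_d}(A)\otimes\mathcal L_\chi,\quad\text{with the action of }w\text{ multiplied by }d(\chi)^{|w|}\tag{2}$$
(cf. [HI, Prop. 1.10]). This also holds for the universal $\chi$. Correspondingly, $\varphi_{\pi\chi}(w)=\chi^{|w|}\varphi_\pi(w)$.

Call a sheaf *finite* if every stalk has cohomology of finite total length; equivalently, it is ULA with compact stalks. It then has a class in
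$$\mathcal K(G)=\prod_{b\in B(G)}R(G_b).$$
The functors $T_V$, $\mathrm{CT}_P$ and $\mathbb D$ preserve finite sheaves, and each stalk of the output depends on finitely many strata of the input. So they induce linear maps of the spaces $\mathcal K$.

Let $T_{V,w,c}[A]$ be the class of the generalized $c$-eigenspace of $w$ on $T_VA$. Put $T_{V,w}=\sum_c c\,T_{V,w,c}$. We filter $\mathcal K(G)$ by $\mathrm{Fil}^n=\prod_b\mathrm{Fil}^nR(G_b)$.

### Families

Let $X$ be a complex torus. A *family over $X$* is a ULA sheaf with coefficients in $\mathcal O(X)$ whose stalks are compact as complexes of $\mathbb C$-representations. Its derived fibres $A_\chi$ are finite.

By (S1) and (S2), $T_V$ and $\mathrm{CT}_P$ preserve families and commute with taking fibres. So does $\mathrm{Eis}_P$ on families with finite support.

The *standard families* are $i_{b!}i_Q^{G_b}(\tau\chi)$, where $\tau$ is irreducible and $\chi$ runs over the unramified characters of the Levi of $Q$. On each stratum, $\mathrm{Fil}^n$ is spanned by fibres of standard families of dimension at least $n$. "Very general" means outside a countable union of proper closed subvarieties.

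**Lemma 2.1.** *Let $A$ be a family over $X$.*

*(a) For an endomorphism $u$ of $A$ and a test function $f$, the function $\chi\mapsto\mathrm{tr}(uf\mid i_b^*A_\chi)$ is regular.*

*(b) Let $Y$ be a countable union of subvarieties of dimension less than $\dim X$ in the Bernstein variety of $G_b$. For very general $\chi$, no constituent of $i_b^*A_\chi$ has cuspidal support in $Y$.*

*Proof.* Part (a) holds because $(i_b^*A)^K$ is perfect over $\mathcal O(X)$.

For (b), the total cohomology $N$ of $i_b^*A$ is finitely generated, so it lies in finitely many Bernstein blocks. Choose $K$ such that every irreducible in these blocks has $K$-fixed vectors. Then $N^K$ is finite over both $\mathcal O(X)$ and the Bernstein centre $\mathfrak z$. Its support in $X\times\operatorname{Spec}\mathfrak z$ is therefore finite over both factors. The cuspidal supports occurring in $i_b^*A_\chi$ lie in the fibre of this support over $\chi$, and this fibre misses $Y$ for very general $\chi$. ∎

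**Lemma 2.2.** *Each $T_{V,w}$ preserves $\mathrm{Fil}^n\mathcal K(G)$.*

*Proof.* Let $A$ be a standard family of dimension at least $n$, and fix $b$. Let $Y$ be the set of cuspidal supports of elliptic representations of Levi subgroups $L\subset G_b$ with $n(L)<n$. By (R1), Lemma 2.1(b) applies to $T_VA$ and $Y$.

By (R2), for very general $\chi$ every constituent of $i_b^*T_VA_\chi$ lies in $\mathrm{Fil}^n$. Hence so does the $b$-component of $T_{V,w}[A_\chi]$. Lemma 2.1(a) and (R2) extend this to all $\chi$. ∎

## 3. Hecke operators and constant terms

The next argument is that of Braverman–Gaitsgory [BG]. In the present setting it was carried out for Borel subgroups in [Ham], and the general compatibility is announced in [HHS].

**Proposition 3.1.** *The functors $\mathrm{CT}_PT_V$ and $T_V\mathrm{Eis}_P$ have finite $W_E$-equivariant filtrations. Their graded pieces are $T_{V_d}\mathrm{CT}_P$ and $\mathrm{Eis}_PT_{V_d}$ respectively, for $d\in\Lambda_M$.*

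*Proof.* Exchanging the two bundles in the Hecke stack twists $V$ by the Chevalley involution [FS, VI.12.1], which commutes with restriction to $\hat M$. So we may assume that $\mathcal S_V$ is the usual Satake sheaf on the fibres of $h_1$.

By base change, $\mathrm{CT}_PT_VA$ is the $!$-pushforward of $h_1^*A\otimes\mathcal S_V\otimes h_2^*I_P$ from $\mathrm{Hck}_G\times_{h_2,\mathrm{Bun}_G}\mathrm{Bun}_P$. This stack is stratified by the parts $\mathrm{Hck}_P^d$ of the Hecke stack of $P$ on which the modification has degree $d$. Fibrewise, this is the stratification by semi-infinite orbits [FS, VI.3.1]. Finitely many strata meet the support of $\mathcal S_V$.

Put $m=\langle2\rho_U,d\rangle$. We claim that on $\mathrm{Hck}^d_P$,
$$h_2^*I_P\cong h_1^*I_P[m](m/2).\tag{3}$$
The modification lowers the degree of the bundle $\mathrm{Lie}\,U$ by $m$, which gives the shift. As in (2), the two pullbacks of $\delta_P^{1/2}$ differ by a twist $(\pm m/2)$ with a universal sign. To find the sign, take modifications whose type is a dominant cocharacter central in $M$. Over $\mathrm{Bun}_P\times\mathrm{Div}^1$, the map $h_2$ is then an isomorphism and $h_1$ is an affine fibration of dimension $m$. Since $I_P^{\otimes2}$ is dualizing, the sign is $+$.

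Now push forward along $\mathrm{Hck}_P^d\to\mathrm{Bun}_P\times_{\mathrm{Bun}_M,h_1}\mathrm{Hck}_M^d$. Under geometric Satake, the local constant term is restriction to $\hat M$ [FS, VI.7.13, VI.9.6, VI.11]. Thus $\mathcal S_V$ pushes forward to $\mathcal S_{V_d}[-m](-m/2)$. The shift and twist cancel against (3). The projection formula and base change identify the $d$-th graded piece with $T_{V_d}\mathrm{CT}_PA$.

For the second filtration, apply the first to $\bar P$ and $V^\vee$, and take left adjoints. ∎

## 4. Proof of Theorem B

Keep the notation of Theorem B, and put $d_0=\deg\beta$.

**Lemma 4.1.** *There are $w\in W_E$ with $|w|\neq0$ and a countable set $\Sigma\subset\mathbb C^\times$ with the following property. For every $\chi\in\hat A_M$, the eigenvalues of $w$ on $i_1^*T_Vi_{b!}(\rho\chi)$ lie in $\Sigma\cdot d_0(\chi)^{|w|}$.*

*Proof.* We may enlarge $E$ and assume that $V|\hat G$ is irreducible. By Verdier duality and (1), the $K$-invariants of our complex are dual, up to shift, to
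$$R\mathrm{Hom}_{G_b(F)}(C_K,\rho'\chi^{-1}),\qquad C_K=R\Gamma_c(\mathrm{Sht}_{K,\mathbb C_p},\mathcal S_\mu).$$
Here $\rho'$ has finite length and is independent of $\chi$. The complex $C_K$ is compact [FS, IX.3].

We use the fact that the Weil descent datum is effective up to a central element, as in [RZ, Ch. 3]. Let $\sigma$ be the Frobenius of $\breve F$, let $q$ be the size of the residue field of $F$, and let $\varpi$ be a uniformizer. Choose a decent representative of $\beta$ [RZ, 1.8]. For some $s$ it is defined over the unramified extension $F_s$ of degree $s$, and
$$\beta\,\sigma(\beta)\cdots\sigma^{s-1}(\beta)=(s\nu_\beta)(\varpi)=:a .$$
The element $a$ is central in $G_b(F)$.

Assume $E\supset F_s$. The bundle $\mathcal E_b$ is defined on the curve $X_S$ for every $S$ over $\mathbb F_{q^s}$. So the moduli problem defines a locally spatial diamond $\mathrm{Sht}_K$ over $\operatorname{Spd}E$, étale over a Schubert variety.

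Choose $w\in W_E$ acting on $\overline{\mathbb F}_q$ by the $q^n$-th power, with $n>0$. Then $s\mid n$. Write points of the tower over $\mathbb C_p$ as pairs $(x,f)$, where $x:S\to\operatorname{Spd}\mathbb C_p$ and $f$ is a modification from the trivial bundle to $\mathcal E_b$. We compare three maps.

- The Galois action is $w_{\rm Gal}(x,f)=(wx,f)$.
- The Weil action comes from $\mathrm{Div}^1=\operatorname{Spd}\mathbb C_p/W_F$. It is $w(x,f)=(wx\circ\mathrm{Fr}_S^{-n},f)$.
- The absolute Frobenius is $\mathrm{Fr}^n(x,f)=(x\circ\mathrm{Fr}_S^n,a^{\pm n/s}f)$.

For the last formula, note that $\mathrm{Fr}_S$ acts trivially on $X_S$. This identifies $(\mathrm{Fr}_S^n)^*\mathcal E_b$ with $\mathcal E_b$. The $\mathbb F_{q^s}$-structure gives another identification, and the two differ by $\beta\sigma(\beta)\cdots\sigma^{n-1}(\beta)=a^{n/s}$.

Put $\gamma=a^{\mp n/s}w$, so that $\gamma\circ\mathrm{Fr}^n=w_{\rm Gal}$. Absolute Frobenius is the identity on topological spaces. Hence $\gamma$ preserves $\mathcal U_{\mathbb C_p}$ for every quasicompact open $\mathcal U\subset\mathrm{Sht}_K$.

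The complex $C_K$ is the colimit of the $R\Gamma_c(\mathcal U_{\mathbb C_p},\mathcal S_\mu)$. These are finite dimensional because $\mathcal S_\mu$ is ULA. So $\gamma$ acts locally finitely on $H^*(C_K)$. This is a finitely generated $G_b(F)$-module and $\gamma$ commutes with $G_b(F)$. Therefore $\gamma$ satisfies a nonzero polynomial equation on $C_K$.

The Newton and Kottwitz points of $\beta$ agree in $\Lambda_M\otimes\mathbb Q$, so $\chi(a^{n/s})=d_0(\chi)^{\pm|w|}$. Let $K$ run through a countable basis of neighbourhoods of $1$. We obtain the lemma with $d_0(\chi)^{\epsilon|w|}$ in place of $d_0(\chi)^{|w|}$, where $\epsilon=\pm1$ depends only on conventions. For $G=M=\mathbb G_m$, formula (2) shows that $\epsilon=1$. ∎

*Proof of Theorem B.* By the slope hypothesis, the part of $\mathrm{Bun}_P$ over $\mathrm{Bun}_M^\beta$ maps isomorphically to $\mathrm{Bun}_G^b$. So for $B=i_{\beta!}\rho$ we have
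$$\mathrm{Eis}_P(B\otimes\mathcal L_\chi)=i_{b!}(\rho\chi\delta_P^{1/2})[-h].$$
Proposition 3.1 gives
$$(-1)^h\,\mathrm{Mant}^c_{b,V}(\rho\chi\delta_P^{1/2})=\sum_d x_d(\chi),\qquad x_d(\chi)=[i_1^*\mathrm{Eis}_PT_{V_d}(B\otimes\mathcal L_\chi)].\tag{4}$$

Take $w$ and $\Sigma$ from Lemma 4.1, applied to $\rho\delta_P^{1/2}$. Enlarge $\Sigma$ by the finitely many eigenvalues of $w$ on the $T_{V_d}B$. By (2), the eigenvalues of $w$ on the constituents of $x_d(\chi)$ lie in $\Sigma\cdot d(\chi)^{|w|}$. For very general $\chi$ these sets are pairwise disjoint.

Thus for $d\ne d_0$, no constituent of $x_d(\chi)$ occurs in another term of (4), on either side. So $x_d(\chi)=0$ for very general $\chi$. By Lemma 2.1(a), the traces of all $w'\times f$ on $x_d(\chi)$, for $w'\in W_E$, are regular in $\chi$. Hence $x_d(1)=0$ for $d\neq d_0$.

The sheaf $T_{V_{d_0}}B$ is supported in degree $0$. Under a Plücker embedding of $G/P$, a degree $0$ reduction of the trivial bundle to $P$ gives a degree $0$ line subbundle of a trivial vector bundle. Such a subbundle is an $F$-rational line. So these reductions are exactly the points of $(G/P)(F)$, and their $M$-bundles are trivial. Therefore
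$$x_{d_0}(1)=i_P^G[i_1^*T_{V_{d_0}}B].$$
For $d\ne d_0$ we have $i_1^*T_{V_d}B=0$ for degree reasons. This proves the formula for $\mathrm{Mant}^c$.

By (S2), the dualizing complexes of the two strata satisfy $\omega_b=\omega_\beta\,\delta_P[-2h]$. Verdier duality therefore turns the formula for $\mathrm{Mant}^c$ and $V'$ into the formula for $\mathrm{Mant}$ and $V$. ∎

## 5. Characters as functions on $B(T)$

In §§5–6, $G$ is quasi-split.

Let $T\subset G$ be a maximal torus. Identify $B(T)$ with $X_*(T)_\Gamma=X^*(\hat T^\Gamma)$, using the sign in (S3). A strongly regular $t\in T(F)$ and a class $\lambda\in B(T)$ give a class $b(\lambda)\in B(G)$ and an element $t_\lambda\in G_{b(\lambda)}(F)$, up to conjugacy.

Conversely, a bundle with a strongly regular automorphism is induced from the centralizer of that automorphism [Gu, Prop. 2.1.4 and §3.2]. Maximal tori of inner twists transfer to quasi-split groups, so every such pair arises from some $(t,\lambda)$.

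Put
$$\mathrm{Ell}(G)=\mathcal K(G)/\mathrm{Fil}^{n(G)+1}=\prod_{b\text{ basic}}\bar R(G_b).$$
By Lemma 2.2, all $T_{V,w}$ act on it. If $T$ is elliptic, then $b(\lambda)$ is basic. For $x\in\mathrm{Ell}(G)$, define $\mathrm{ch}_x(t,\lambda)$ to be $e(b(\lambda))$ times the character of $x_{b(\lambda)}$ at $t_\lambda$. By (R1), $\mathrm{ch}_x$ determines $x$.

The formula of [HKW, Thm. 6.5.2] (see also [Gu, §5]), applied to each group $G_{b(\lambda)}$, reads
$$\mathrm{ch}_{T_Vx}(t,\lambda)=\sum_{\nu\in X_*(T)}\dim V[\nu]\;\mathrm{ch}_x(t,\lambda+\nu).\tag{5}$$
Thus $f\in\mathcal R_G:=\mathcal O(\hat G)^{\hat G}$ acts by convolution with $f|_{\hat T^\Gamma}\in\mathbb C[B(T)]$.

For elliptic $T$, the identity component of $\hat T^\Gamma$ is the central torus $\hat A_G$. Only finitely many subgroups $\hat T^\Gamma$ occur, up to conjugacy. So some $\varepsilon_G\in\mathcal R_G$ equals $1$ on $\hat A_G$ and $0$ on all their other components. It acts by averaging $\mathrm{ch}_x(t,\lambda)$ over the $\lambda$ of a given degree.

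Put $\mathrm{Ell}^{\rm st}(G)=\varepsilon_G\mathrm{Ell}(G)$. On this space $\mathrm{ch}_x(t,\lambda)$ depends only on $\deg\lambda$ and the stable class of $t$, because passing to a stable conjugate translates $\lambda$ by a torsion element.

If $V=V_d\neq0$, then $T_V/\dim V$ acts on $\mathrm{Ell}^{\rm st}(G)$ as translation by $d$. We use these translations to identify
$$\mathrm{Ell}^{\rm st}(G)=\mathrm{Fun}(\Lambda_G,S(G)),$$
where $S(G)$ is the part of degree $0$. Hecke operators preserve parameters, so $S(G)=\bigoplus_\varphi S(G)_\varphi$. The projection $S(G)\to\bar R(G)$ to the stratum $b=1$ is injective and respects parameters.

For $\Theta$ stable, let $\mathrm{st}(\Theta)$ be the image of $A_\Theta$ in $\mathrm{Ell}(G)$. It has $\mathrm{ch}(t,\lambda)=\Theta(t)$, so it is a constant function on $\Lambda_G$.

We now add the Weil action to (5) on the stable part.

**Proposition 5.1.** *For $x\in\mathrm{Fun}(\Lambda_G,S(G)_\varphi)$,*
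$$(T_{V,w}x)(d')=\sum_d\mathrm{tr}(\varphi(w)\mid V_d)\,x(d'+d).$$

*Proof.* We may assume that $V=V_d\ne0$ and that $x$ lies in the space $N$ of finitely supported functions with values in $S(G)_\varphi$. Let $S_\varphi\subset\hat G$ be the centralizer of the semisimple parameter $\varphi$; it is reductive. Let $\mathcal K_\varphi\subset\mathcal K(G)$ be spanned by the finite sheaves with finite support and parameter $\varphi$.

*Step 1: class functions on $S_\varphi$ act on $\mathcal K_\varphi$.* Let $Z$ be the component of $Z^1(W_F,\hat G)$ containing $\varphi$. For a representation $W$ of $\hat G$, let $\mathfrak E_W$ be the algebra of $\hat G$-equivariant endomorphisms of $W\otimes\mathcal O_Z$. It acts on $T_W$ through the spectral action [FS, X.1].

For $u\in\mathfrak E_W$, define an operator $\mathsf t(u)$ on $\mathcal K_\varphi$ by weighting the generalized eigenspaces of $u$ by their eigenvalues. The map $\mathsf t$ is linear and vanishes on commutators. It takes direct sums to sums and tensor products to products. It sends the tautological endomorphism $w$ to $T_{W,w}$.

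The orbit of $\varphi$ is closed, so evaluation $\mathfrak E_W\to\mathrm{End}_{S_\varphi}(W)$ is surjective. If $u(\varphi)=0$, the non-leading coefficients of the characteristic polynomial of $u$ are invariant functions vanishing at $\varphi$. By Cayley–Hamilton, $u$ then acts nilpotently, and $\mathsf t(u)=0$.

So $\mathsf t$ factors through the semisimple algebra $\mathrm{End}_{S_\varphi}(W)$ modulo commutators. Hence $\mathsf t(u)$ depends only on the function $s\mapsto\mathrm{tr}(s\,u(\varphi)\mid W)$ on $S_\varphi$. Every regular class function on $S_\varphi$ has this form, so we obtain a ring homomorphism
$$\mathcal O(S_\varphi)^{S_\varphi}\to\mathrm{End}(\mathcal K_\varphi).$$

Let $f_{W,w,c}$ be the character of $S_\varphi$ on the generalized $c$-eigenspace of $\varphi(w)$ in $W$. Comparing all powers of $w$ shows that it acts by $T_{W,w,c}$. Let $\mathcal B$ be the algebra generated by these functions, for all $E$, all $W$ with a single $\hat A_G$-weight, and all $w,c$. It contains the image of $\mathcal R_G$. Each generator acts as a linear combination of the $T_{W,w^m}$. By Lemma 2.2 and commutation with $\varepsilon_G$, the algebra $\mathcal B$ acts on $N$.

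*Step 2: the image of $\mathcal B$ in $\mathrm{End}(N)$ is reduced.* Let $\mathcal O=\mathcal O(\hat A_G)$ be the universal unramified character. For representations $\pi,\pi'$ on the same basic stratum, let $\langle\pi,\pi'\rangle$ be the Euler characteristic of the localization of $R\mathrm{Hom}(\pi\otimes\mathcal O,\pi')$ at $1\in\hat A_G$. Declare different strata orthogonal.

Let $G_b^1$ be the common kernel of the unramified characters. For irreducibles, Frobenius reciprocity gives
$$\langle\pi,\pi'\rangle=\sum_i(-1)^i\dim\mathrm{Ext}^i_{G_b^1}(\pi,\pi')^{G_b(F)}.$$
This is the pairing of (R4). So it extends to a positive definite Hermitian form on $N$.

For $b,b'$ basic, $i_{b'}^*T_Wi_{b!}$ is left adjoint to $i_b^*T_{W^\vee}i_{b'*}$. Apply this adjunction to $\pi\otimes\mathcal O$ and $\pi'$, and use (2). The factor $d(\chi)^{|w|}$ equals $1$ at $\chi=1$. Also, $i_{b'*}\pi'$ and $i_{b'!}\pi'$ have the same class in $\mathrm{Ell}(G)$. We get
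$$\langle T_{W,w,c}\,\pi,\pi'\rangle=\langle\pi,T_{W^\vee,w,1/c}\,\pi'\rangle .$$
These operators are defined over $\mathbb Z$, so they are Hermitian adjoints. The image of $\mathcal B$ is thus commutative and closed under adjoints. Its elements are normal operators, and a normal nilpotent operator is zero.

*Step 3: conclusion.* Let $J\subset\mathcal R_G$ be the ideal of functions vanishing on $\hat A_G$. By (5), it kills $N$. Consider
$$f(s)=\mathrm{tr}(s\varphi(w)\mid V)-\frac{\mathrm{tr}(\varphi(w)\mid V)}{\dim V}\,\mathrm{tr}(s\mid V).$$
This element of $\mathcal B$ vanishes on $\hat A_G$.

The ring $\mathcal O(S_\varphi)^{S_\varphi}$ is finite over $\mathcal R_G$ [Seg, Prop. 3.2]. So $\mathcal B$ is finitely generated, and each of its characters is evaluation at a semisimple $s\in S_\varphi$. If the character kills $J$, then $s$ is conjugate into the central torus $\hat A_G$, and hence lies in it.

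By the Nullstellensatz, a power of $f$ lies in $J\mathcal B$. By Step 2, $f$ kills $N$. This is the assertion. ∎

## 6. Wall-crossing

For $P=MU$, let $c_P:\mathcal K(G)\to\mathrm{Ell}(M)$ be the elliptic part of $\mathrm{CT}_P$, and put $s_P=\varepsilon_Mc_P$. By Proposition 3.1, both maps intertwine $T_{V,w}$ with $T_{V|\hat M,w}$.

Call $d\in\Lambda_M$ *$P$-positive* if $\mathrm{sl}(d)$ is nonnegative on the roots in $U$. Every $d$ is positive for some $P$ with Levi $M$, and $0$ is positive for all of them.

**Lemma 6.1.**

*(a) If $c_P(x)$ vanishes in $P$-positive degrees whenever $n(M)<n$, then $x\in\mathrm{Fil}^n$.*

*(b) If $x\in\mathrm{Fil}^{n(M)}$, the degree $0$ part of $c_P(x)$ is the same for all $P$ with Levi $M$.*

*(c) For $\Theta$ stable, $c_P(A_\Theta)=\mathrm{st}(r_P\Theta)$ in $P$-positive degrees.*

*Proof.* Let $\beta\in B(M)$ be basic of $P$-positive degree, with image $b$. The slope zero part of $U$ defines a parabolic $M_\beta U'$ of $G_b$.

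Bundles with nonnegative slopes have no $H^1$. So the fibre of $\mathfrak q$ over $\beta$ is the classifying stack of an extension of $U'(F)$ by positive Banach–Colmez spaces. By (S2), $\mathfrak q_!(-\otimes\delta_P[-2h])$ is left adjoint to $\mathfrak q^*$, so it takes $U'$-coinvariants. Therefore
$$i_\beta^*\mathrm{CT}_PA=\delta_P^{-1/2}\,(i_b^*A)_{U'}[h].\tag{6}$$

Every Levi subgroup $L'$ of every $G_b$ occurs as such an $M_\beta$. Indeed, take an elliptic maximal torus of $L'$. Reduction to this torus, as in §5, gives $T\subset M_b$ and $\lambda\in B(T)$. Let $M$ be the centralizer of the split part of $T$, and let $\beta$ be the image of $\lambda$. Then $\beta$ is basic and $M_\beta=L'$. Choose $P$ so that $\deg\beta$ is $P$-positive.

Now (a) and (b) follow from (6) and (R2). Part (c) follows from (6), (R3) and the identity $(-1)^he_G(b)=e_M(\beta)$. ∎

**Lemma 6.2.** *If $P$ and $P'$ have the same Levi $M$, then $s_P=s_{P'}$ on $\mathrm{Fil}^{n(M)}\mathcal K(G)$.*

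*Proof.* Put $n=n(M)$. Let $x\in\mathrm{Fil}^n$ and $y=s_Px-s_{P'}x$. By Lemma 6.1(b), $y(0)=0$. By Lemma 2.2, the same holds with $T_{V,w^m}x$ in place of $x$. So Proposition 5.1 gives
$$\sum_d\mathrm{tr}(\varphi(w)^m\mid V_d)\,y_\varphi(d)=0\tag{7}$$
for all $V,w,m$ and all parameters $\varphi$ of $M$.

Fix $d_1\in\Lambda_M$. Choose $V$ with $V_{d_1}\ne0$, and $w$ with $|w|\ne0$. Call $\varphi$ *bad* if $\varphi(w)$ has a common eigenvalue on two different $V_d$. If $\varphi$ is not bad, then (7) and linear independence of the sequences $(c^m)_m$ give $y_\varphi(d_1)=0$.

Twisting by $\chi$ multiplies the eigenvalues on $V_d$ by $d(\chi)^{|w|}$. So, by (R1), the cuspidal supports of elliptic representations with bad parameter lie in countably many subvarieties of dimension less than $n$.

Let $x=[A_\chi]$ for a standard family $A$ of dimension at least $n$. Apply Lemma 2.1(b) to $\mathrm{CT}_PA$ and $\mathrm{CT}_{P'}A$ on every basic stratum. For very general $\chi$, no bad parameter occurs in $y$, and so $y(d_1)=0$.

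The condition $y(d_1)=0$ says that a fixed linear combination of Hecke translates of $[\mathrm{CT}_PA_\chi]-[\mathrm{CT}_{P'}A_\chi]$ has zero elliptic character on the stratum $1$. By Lemma 2.1(a), it holds for all $\chi$. Since $y(d_1)$ depends on only finitely many strata of $x$, the lemma follows. ∎

**Proposition 6.3.** *Let $P=MU$ be maximal and $\Theta$ stable. If $x\in\mathcal K(G)$ satisfies $c_G(x)=\mathrm{st}(\Theta)$, then*
$$s_Px-s_{\bar P}x=\mathrm{st}(r_P\Theta)-\mathrm{st}(r_{\bar P}\Theta).$$

*Proof.* Here $n(M)=n(G)+1$. By Lemma 6.2, $s_P-s_{\bar P}$ factors through an $\mathcal R_G$-linear map
$$\partial:\mathrm{Ell}(G)\to\mathrm{Fun}(\Lambda_M,S(M)).$$
Put $y=\partial\,\mathrm{st}(\Theta)$. Computing with $A_\Theta$ and Lemma 6.1(c), we see that $y(0)$ has the asserted value. It remains to show that $y$ is constant.

*The function $y$ is affine.* By (5), each $f\in\mathcal R_G$ acts on $\mathrm{st}(\Theta)$, and hence on $y$, by $f(1)$. The functions $f-f(1)$ have $1$ as their only common zero on $\hat A_M$. So a power of the augmentation ideal of $\mathbb C[\Lambda_M]$ kills $y$, which means that $y$ is a polynomial.

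It is invariant under translation by the characters of $\hat G$. These span a hyperplane $k=0$ in $\Lambda_M\otimes\mathbb Q$, so $y=g\circ k$ for a polynomial $g$ in one variable. The adjoint representation gives
$$\sum_\alpha\big(g(z+k(\alpha))-g(z)\big)=0,$$
where $\alpha$ runs over the roots of $\hat G$. We have $\sum k(\alpha)=0$ and $\sum k(\alpha)^2>0$. If $g$ had degree $m\ge2$, the coefficient of $z^{m-2}$ on the left would be nonzero. So $\deg g\le1$.

*The function $y$ is even.* Choose an $F$-pinning with torus in $M$ and Borel in $P$. Let $\theta$ be the Chevalley involution of $G$ that inverts this torus. It is defined over $F$, preserves $M$, and exchanges $P$ with $\bar P$. For strongly regular $t$, the element $\theta(t)^{-1}$ is stably conjugate to $t$. This holds both in $G$ and in $M$.

Put $\iota=\theta^*\mathbb D$, on $\mathrm{Bun}_G$ and on $\mathrm{Bun}_M$. Both $\theta^*$ and $\mathbb D$ exchange $\mathrm{CT}_P$ with $\mathrm{CT}_{\bar P}$, so $\iota$ commutes with each of them. Basic strata are open, so on elliptic parts
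$$\mathrm{ch}_{\iota x}(t,\lambda)=\mathrm{ch}_x(\theta(t)^{-1},\theta\lambda),\qquad\deg\theta\lambda=-\deg\lambda .$$
Thus $\iota$ fixes $\mathrm{st}(\Theta)$, commutes with $\varepsilon_M$, and acts on $\mathrm{Fun}(\Lambda_M,S(M))$ by $d\mapsto-d$. Hence $y(-d)=y(d)$.

An even affine function is constant. ∎

**Theorem 6.4.** *For $\Theta$ stable, $c_P(A_\Theta)=\mathrm{st}(r_P\Theta)$ for all $P$, in all degrees.*

*Proof.* Choose $\eta\in\mathcal R_G$ with $\eta(1)=1$ that vanishes on every non-identity component of $\hat T^\Gamma$, for every maximal torus $T$. This is possible because these components have closed image in $\hat G/\!/\hat G$, and that image misses the class of $1$. By (5), $\eta=\eta\varepsilon_M$ on each $\mathrm{Ell}(M)$, and $\eta$ fixes constant functions.

Put $A=A_\Theta$ and $A'=\eta A$. We prove by induction on $n$ that
$$s_Q(A)=\mathrm{st}(r_Q\Theta)\quad\text{whenever the Levi }L\text{ of }Q\text{ has }n(L)<n.\tag{8}$$
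For $n=n(G)+1$ this is the definition of $\mathrm{st}$.

Assume (8) for $n$. For such $Q$ we have $c_Q(A')=\eta\,s_Q(A)=\mathrm{st}(r_Q\Theta)$. By Lemma 6.1(c) and (a), $A-A'\in\mathrm{Fil}^n$.

Let $n(M)=n$, and let $P,P'$ be adjacent parabolics with Levi $M$. They generate a parabolic $Q$ whose Levi $L\supset M$ has $n(L)=n-1$. They meet $L$ in opposite maximal parabolics. Apply Proposition 6.3 to $L$, the class $\mathrm{CT}_QA'$ and the stable character $r_Q\Theta$. This gives
$$s_PA'-s_{P'}A'=\mathrm{st}(r_P\Theta)-\mathrm{st}(r_{P'}\Theta).$$
By Lemma 6.2, the same holds with $A$ in place of $A'$.

So $s_PA-\mathrm{st}(r_P\Theta)$ is the same function for all $P$ with Levi $M$. By Lemma 6.1(c), it vanishes in $P$-positive degrees. These cover $\Lambda_M$ as $P$ varies, so it is zero. This proves (8) for $n+1$.

For large $n$ we have $\mathrm{Fil}^n=0$. Hence $A=A'$, and $c_Q(A)=\mathrm{st}(r_Q\Theta)$ for all $Q$. ∎

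## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* We first prove that $T_VA_\Theta=A_\Theta\boxtimes\xi$.

Suppose $G$ is quasi-split. By (S1), every parameter $\varphi$ occurring in $r_P\Theta$ satisfies $\mathrm{tr}(\varphi(w)\mid V)=\mathrm{tr}\,\xi(w)$. Since $S(M)\to\bar R(M)$ is injective, only these parameters occur in the constant function $\mathrm{st}(r_P\Theta)$. Proposition 3.1, Theorem 6.4 and Proposition 5.1 give
$$c_P(T_{V,w}A_\Theta)=T_{V|\hat M,w}\,\mathrm{st}(r_P\Theta)=\mathrm{tr}\,\xi(w)\cdot c_P(A_\Theta).$$
By Lemma 6.1(a), the maps $c_P$ are jointly injective. So $T_{V,w}A_\Theta=\mathrm{tr}\,\xi(w)\,A_\Theta$ for all $w$, as required.

Suppose next that $G$ has connected centre. Then $G\cong G^*_{b_0}$ for some basic $b_0$. The isomorphism $\mathrm{Bun}_G\cong\mathrm{Bun}_{G^*}$ of [FS, III.4] commutes with Hecke operators and changes the signs $e(b)$ by a common factor. So the identity holds for $G$.

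In general, take a $z$-embedding $G\subset G_z$ [Kal, §5.1], with the corresponding embedding $G^*\subset G_z^*$. The centre $Z_z$ is connected, and $G_z^*(F)=Z_z(F)G^*(F)$. Decomposing $\Theta$ by central characters preserves stability, so we may assume it has only one. Extending that character to $Z_z(F)$ extends $\Theta$ to a stable $\Theta_z$. By (S1), $\Theta_z$ satisfies the hypothesis for the inflation of $V$.

Pullback along $\mathrm{Bun}_G\to\mathrm{Bun}_{G_z}$ commutes with $T_V$ [FS, proof of IX.6.1]. On stalks it is restriction of representations, so it sends $A_{\Theta_z}$ to $A_\Theta$. This proves the identity for all $G$.

Finally, apply the identity to $\Theta^\vee$ and $V'$, where the eigenvalue is $\xi^\vee$, and dualize. We get
$$T_V\mathbb DA_{\Theta^\vee}=\mathbb DA_{\Theta^\vee}\boxtimes\xi.$$
The dualizing complex of $\mathrm{Bun}_G^b$ is $\delta_{P_b}$ in even degree [HI, Cor. 1.7], and $(r_P\Theta^\vee)^\vee=r_{\bar P}\Theta$. Hence
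$$\mathbb DA_{\Theta^\vee}=\sum_be(b)[i_{b*}\mathrm{Red}_b\Theta].$$
Taking the stalk at $b=1$ gives the averaging formula. ∎

*Proof of Corollary C.* For standard $P=MU$ and $d\in\Lambda_M$, put
$$X_P(d)=\sum_\varphi i_P^G\big((r_{\bar P}\Theta)_\varphi\big)\boxtimes(V_d\circ\varphi),$$
$$Y_P(d)=\sum_{\beta\text{ basic},\ \deg\beta=d}e_M(\beta)\,i_P^G\,\mathrm{Mant}^M_{\beta,V}\big((r_{\bar P}\Theta)^{M_\beta}\big).$$

Let $Q$ be standard with Levi $L$. Apply Theorem A to $L$, to $V_d$, and to each $(r_{\bar Q}\Theta)_\varphi$, which is stable by (R3) and [Han]. Each element of $B(L)$ has a unique Harder–Narasimhan reduction to a standard Levi subgroup, and we apply Theorem B to that reduction. Inducing to $G$ gives
$$X_Q(d)=\sum_{P\subset Q}\ \sum_{d'\mapsto d}\tau_P^Q(\mathrm{sl}\,d')\,Y_P(d').$$
Here $\tau_P^Q$ is the characteristic function of the open chamber of $P\cap L$. All these sums are finite.

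Let $\hat\tau_Q$ be the characteristic function of the cone on which the fundamental weights of $Q$ are positive. Langlands' combinatorial lemma states that
$$\sum_{Q\supset P}(-1)^{n(L)-n(G)}\tau_P^Q\,\hat\tau_Q$$
is $1$ if $P=G$ and $0$ otherwise. Its use for Harder–Narasimhan recursions goes back to [LR].

Multiply the formula for $X_Q(d)$ by $(-1)^{n(L)-n(G)}\hat\tau_Q(\mathrm{sl}\,d)$, and sum over $Q$ and $d$. On the right only $\sum_dY_G(d)$ survives. This is the corollary. ∎
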